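# The hyperbolic Liouville and sinh-Gordon equations: the sharp threshold, and mixing Gibbs dynamics for all $\beta^2<8\pi$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the wave equation on $\mathbb T^2$ with Wick-ordered exponential nonlinearity and free-field data, with or without damping and white-noise forcing. We show that it has a phase transition at
$$\beta_*^2=8\pi(2-\sqrt3)\approx2.14\pi .$$
Below $\beta_*$ the Liouville and sinh-Gordon equations are locally well-posed for either sign, and globally well-posed in the defocusing case. Above $\beta_*$ the focusing Liouville equation has no solution on any time interval, and its smooth approximations blow up instantly. The defocusing equations survive the transition: for all $\beta^2<8\pi$ we construct global solutions that preserve the Gibbs measure. With damping, these solutions mix exponentially at a rate independent of all parameters.

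## 1. Introduction

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, $\beta>0$, $\lambda_+\ne0$, $\lambda_-\in\mathbb R$ and $\nu\in\{0,1\}$. Let $\xi$ be space-time white noise. We consider
$$\mathcal Lu+\beta\lambda_+:\!e^{\beta u}\!:-\;\beta\lambda_-:\!e^{-\beta u}\!:\;=\sqrt{2\nu}\,\xi,\qquad \mathcal L=\partial_t^2+\nu\partial_t+1-\Delta. \tag{1}$$
This is the *Liouville* equation if $\lambda_-=0$ and the *sinh-Gordon* equation if $\lambda_+=\lambda_-$. It is *defocusing* if $\lambda_\pm\ge0$. The defocusing Gibbs measure is non-Gaussian exactly in the subcritical range $\beta^2<8\pi$, which we assume throughout.

### Previous results

The defocusing parabolic equations are understood in the whole subcritical range. This is due to Hoshino, Kawabi and Kusuoka [HKK] and Chevyrev and Hofstetter [CH], following [G, ORW].

Much less is known for (1). Oh, Robert and Wang [ORW] constructed the defocusing Liouville dynamics for $\beta^2<\frac{32-16\sqrt3}5\pi\approx0.86\pi$. For $\nu=0$ this answered a question of Sun and Tzvetkov [ST] in that range. The best results I know of are those of Forlano and Zine [FZ].

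| | [FZ] | This paper |
|---|---|---|
| Local well-posedness, either sign | $\beta^2<6\pi/5$ | $\beta^2<\beta_*^2$ |
| Non-existence, focusing Liouville | — | $\beta^2>\beta_*^2$ |
| Global well-posedness, defocusing Liouville | $\beta^2<6\pi/5$ | $\beta^2<\beta_*^2$ |
| Global well-posedness, defocusing sinh-Gordon | $\beta^2<2\pi/11$ | $\beta^2<\beta_*^2$ |
| Existence of Gibbs dynamics | as above | $\beta^2<8\pi$ |
| Convergence to equilibrium ($\nu=1$) | — | $\beta^2<8\pi$ |

### Setting

Write $z=(t,x)$, $\Lambda_T=[0,T]\times\mathbb T^2$ and $\vec u=(u,\partial_tu)$. Fix $\epsilon>0$ and let $\mathcal H=H^{-\epsilon}\times H^{-1-\epsilon}$. Let $\rho_0$ be the product of the free field with covariance $(1-\Delta)^{-1}$ and spatial white noise. Under $\mathbb P$, the data have law $\rho_0$ and are independent of $\xi$. The solution $\Psi$ of $\mathcal L\Psi=\sqrt{2\nu}\xi$ with these data is stationary, and $\vec\Psi\in C(\mathbb R_+;\mathcal H)$.

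Let $\eta$ be a real, even Schwartz function with integral one, and let $Q_N$ be spatial convolution with $N^2\eta(N\cdot)$. Put
$$C_N=e^{-\frac{\beta^2}2\mathbb E(Q_N\Psi)^2},\qquad V_N(y)=C_N(\lambda_+e^{\beta y}+\lambda_-e^{-\beta y}),\qquad \Theta_N^\pm=C_Ne^{\pm\beta Q_N\Psi}.$$
We treat both regularizations used in [ORW]:

* **(A)** $\mathcal Lu_N+V_N'(u_N)=\sqrt{2\nu}Q_N\xi$ with data $Q_N\vec\Psi(0)$. Set $v_N=u_N-Q_N\Psi$ and $S_N=\mathrm{Id}$.
* **(B)** $\mathcal Lu_N+Q_NV_N'(Q_Nu_N)=\sqrt{2\nu}\xi$ with data $\vec\Psi(0)$. Set $v_N=u_N-\Psi$ and $S_N=Q_N$.

A scheme is *positive* if it is (A), or (B) with $\eta\ge0$.

Let $D$ be the forward fundamental solution of $\mathcal L$. The symbol $*$ denotes space-time convolution, with all sources set to zero for $t<0$. In both schemes
$$v_N=-S_ND*\big(\beta\lambda_+e^{\beta S_Nv_N}\Theta_N^+-\beta\lambda_-e^{-\beta S_Nv_N}\Theta_N^-\big). \tag{2}$$
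The $\Theta_N^\pm$ converge to Gaussian multiplicative chaos measures $\Theta^\pm$ that do not depend on $\eta$. The limit equation is
$$v=-D*\big(\beta\lambda_+e^{\beta v}\Theta^+-\beta\lambda_-e^{-\beta v}\Theta^-\big),\qquad u=\Psi+v. \tag{3}$$
A *solution* on $\Lambda_T$ is a Borel function $v$ such that both measures in (3) are finite and (3) holds almost everywhere, with an absolutely convergent integral. "Almost everywhere" and "bounded" refer to the measure $dz+|\lambda_+|\Theta^++|\lambda_-|\Theta^-$.

In the defocusing case let $d\rho_N\propto\exp(-\int V_N(Q_Nu)\,dx)\,d\rho_0$. By Jensen's inequality these densities are bounded uniformly in $N$. By (G3) below, $\rho_N$ converges in total variation to the Gibbs measure $\rho$, which is equivalent to $\rho_0$. We write $\mathbb P_N$ and $\mathbb P_\rho$ when the data have law $\rho_N$ and $\rho$.

### Results

**Theorem 1 (below the threshold).** *Let $\beta<\beta_*$.*

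*(a) Almost surely, (3) has a continuous solution $v$ on a maximal interval $[0,T_*)$ with $T_*>0$. It is unique among locally bounded solutions. For both schemes, on the event $\{T_*>T\}$, we have $v_N\to v$ in $C(\Lambda_T)$ and $\vec u_N\to\vec u$ in $C([0,T];\mathcal H)$, in probability.*

*(b) In the defocusing case $T_*=\infty$ almost surely, and $\vec u$ is stationary under $\mathbb P_\rho$. For the defocusing Liouville equation, $v$ is unique among all solutions.*

**Theorem 2 (the threshold is sharp).** *Let $\beta_*^2<\beta^2<8\pi$.*

*(a) Almost surely, whatever the signs of $\lambda_\pm$, no solution of (3) is bounded on any nonempty open set.*

*(b) Let $\lambda_+<0=\lambda_-$. Almost surely, (3) has no solution on any $\Lambda_T$. In scheme (A), the lifespan of $u_N$ tends to $0$ in probability. In every positive scheme, $\int v_N(T,x)\,dx\to+\infty$ in probability for each $T\in(0,1]$, the integral being read as $+\infty$ after blow-up.*

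**Theorem 3 (the whole subcritical range).** *Let $\beta^2<8\pi$ and $\lambda_\pm\ge0$.*

*(a) Let $\lambda_-=0$ and use a positive scheme, under $\mathbb P$ or $\mathbb P_\rho$. The pairs $(\vec\Psi,\vec u_N)$ are tight in $C(\mathbb R_+;\mathcal H)^2$. Every limit has the form $u=\Psi+v$, where $v$ is a global solution of (3). In particular, (3) almost surely has a global solution.*

*(b) For any $\lambda_\pm\geq0$, use scheme (B) under $\mathbb P_\rho$. The pairs $(\vec\Psi,\vec u_N)$ are tight. In every limit, $\vec u$ is stationary with marginal $\rho$, does not anticipate the noise, and solves (1) in distributions. Here $:\!e^{\pm\beta u(t)}\!:$ is the chaos of the field $u(t)$.*

*(c) If $\nu=1$, every limit in (b) satisfies*
$$|\operatorname{Cov}(F,G)|\le 2e^{-t/26}\|F\|_{L^2}\|G\|_{L^2} \tag{4}$$
*whenever $F$ depends on $\vec u|_{[0,s]}$ and $G$ on $\vec u|_{[s+t,\infty)}$. If the process is reweighted by a density $f(\vec u(0))$, for instance so that it starts from $\rho_0$, then the law of $\vec u(t)$ converges to $\rho$ in total variation.*

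For $\beta<\beta_*$, the limit in Theorem 3 is the solution of Theorem 1. **For $\beta_*^2\le\beta^2<8\pi$, I do not prove uniqueness of the defocusing solutions**, so the convergence there is in law along subsequences. Theorems 1 and 2 leave the single value $\beta=\beta_*$ undecided.

### The idea

Put $\gamma=\beta/\sqrt{2\pi}$ and $\phi=\sqrt{2\pi}\,\Psi$. Then $\beta^2<8\pi$ means $\gamma<2$, and $\beta<\beta_*$ means $\gamma<\sqrt6-\sqrt2$.

The field $\phi$ is log-correlated in three variables. Heuristically, a ball of radius $r$ on which $\phi\approx a\log(1/r)$ contributes $r^{2+\gamma^2/2-a\gamma}$ to $D*\Theta^+$. So we need
$$a\gamma-\gamma^2/2<2. \tag{5}$$
The thickest points have $a=\sqrt6$, and (5) then gives $\beta_*$. Typical points of $\Theta^+$ have $a=\gamma$, and (5) then gives $8\pi$.

The difficulty is that $D$ is singular on a whole cone. Controlling all cones at once requires high moments, which the chaos does not have. Lemma 5 shows that after removing the points thicker than $a$, condition (5) alone gives moments of *every* order. Both existence theories follow from this lemma.

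The use of positivity comes from [G, ORW], and the $L^\infty$ approach in physical space from [FZ]. Removing thick points is standard in second-moment arguments [Be].

## 2. Preliminaries

Implicit constants may depend on the parameters and on an upper bound for $T$, but never on $N$.

### Kernels

We define kernels on $\mathbb R\times\mathbb R^2$ and periodize them in $x$ without changing notation. With $\tau=\sqrt{t^2-|x|^2}$ and $m=\sqrt{1-\nu^2/4}$,
$$D=\mathbf 1_{t>|x|}\,e^{-\nu t/2}\frac{\cos(m\tau)}{2\pi\tau},\qquad |D|\le K:=\frac{\mathbf 1_{t>|x|}}{\sqrt{t(t-|x|)}} .$$
Thus $D\ge0$ for $t\le1$, and $D\ge-C_T$ for $t\le T$.

Let $\chi$ be continuous and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $D_\delta$ and $K_\delta$ be $D$ and $K$ multiplied by $\chi((t-|x|)/\delta)$. We use the following properties:

* $D-D_\delta$ and $K-K_\delta$ are continuous.
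* $|D_\delta|\le K_\delta$, and $K_\delta$ is lower semicontinuous.
* $K_\delta=K$ for $t\le\delta$.
* For small $\delta$, $D_\delta\ge0$ on $\{t\le T\}$.

For $1\le q<2$ and $t\le T$, polar coordinates give
$$\|K_\delta(t,\cdot)\|_{L^q}\lesssim\delta^{1/q-1/2}. \tag{6}$$

We also use a compactness statement.

**(C)** *If $p>1$, the map $f\mapsto(D*f,\partial_tD*f)$ sends bounded subsets of $L^p_tL^1_x(\Lambda_T)$ to relatively compact subsets of $C([0,T];\mathcal H)$.*

Indeed, the $n$-th Fourier coefficients of the two components are $O(\langle n\rangle^{-1})$ and $O(1)$, and each is equicontinuous in $t$.

### The field

Let $\phi_N=Q_N\phi$ and $\phi_\infty=\phi$. For $1\le M\le N\le\infty$, $M<\infty$ and $z,z'\in\Lambda_T$,
$$\mathbb E\,\phi_M(z)\phi_N(z')=\log\min(M,|z-z'|^{-1})+O(1). \tag{7}$$

To see this, note that the covariance $c_n(t)$ of the $n$-th mode of $\Psi$ solves the homogeneous equation for $t>0$, with $c_n(0)=\langle n\rangle^{-2}$ and $c_n'(0)=0$. So $-c_n'$ is the symbol of $D$. The covariance of $\Psi$ is therefore
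$$(1-\Delta)^{-1}\delta_0(x)-\int_0^{|t|}D(s,x)\,ds .$$
The first term is $-\frac1{2\pi}\log|x|+O(1)$. The integral vanishes for $|t|\le|x|$, and otherwise equals $\frac1{2\pi}\log\frac{|t|+\sqrt{t^2-|x|^2}}{|x|}+O(1)$. Hence $\phi$ has covariance $-\log|z-z'|+O(1)$. The kernel of $Q_MQ_N$ has integral one and is $O(M^2(1+M|x|)^{-3})$. Averaging against it gives (7).

Since $\mathbb E|\nabla_{t,x}\phi_M|^2\lesssim M^2$, Dudley's bound and the Borell–TIS inequality give, for $b>0$ and any ball $B$ of radius $1/M$,
$$\mathbb P\Big(\sup_B|\phi_M|>b\log M\Big)\lesssim M^{-b^2/2}. \tag{8}$$

### Multiplicative chaos

We use three standard facts. By (7) and Kahane's convexity inequality [K], the moment bounds reduce to those for a standard log-correlated field [RV, Propositions 3.5 and 3.6] and scaling. Convergence then follows from Shamov's approximation theorem [S], which requires uniform integrability and convergence of the fields and of their covariances.

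**(G1)** For $b^2<6$, the measures $\Theta_N^{[b]}=\exp(b\phi_N-\frac{b^2}2\mathbb E\phi_N^2)\,dz$ converge vaguely in probability to a measure $\Theta^{[b]}$. In particular $\Theta^\pm=\Theta^{[\pm\gamma]}$.

**(G2)** For $s>0$ and a ball $B_r\subset\Lambda_T$ of radius $r\le1$,
$$\mathbb E\,\Theta^{[b]}(B_r)^{-s}\lesssim r^{-3s-b^2s(s+1)/2}.$$
In particular $\Theta^{[b]}$ charges every nonempty open set.

**(G3)** Since $\gamma<2$, the measures $C_Ne^{\pm\beta Q_Nu}dx$ converge in $\rho_0$-probability to measures $:\!e^{\pm\beta u}\!:$. Their masses are bounded in $L^p(\rho_0)$ for some $p>1$. Consequently $\Theta^\pm_N$ is bounded in $L^p(\mathbb P;L^p_tL^1_x)$, and $\Theta^\pm={:\!e^{\pm\beta\Psi(t)}\!:}\,dt$ charges no time slice.

### The regularized Gibbs dynamics

**Lemma 4.** *In the defocusing case, scheme (B) is globally solvable and $\vec u_N$ is stationary under $\mathbb P_N$. If $\nu=1$, it satisfies (4) under $\mathbb P_N$.*

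*Proof.* The energy $E=\frac12\|\vec v_N\|_{H^1\times L^2}^2+\int V_N(Q_Nu_N)$ satisfies $E'\le\beta\|\partial_tQ_N\Psi\|_\infty E$. This gives global existence.

Now compose $Q_N$ with the projection onto frequencies $|n|\le J$. As $J\to\infty$, the nonlinearity converges uniformly on bounded subsets of $H^{-\epsilon}$, on which its limit is Lipschitz. So the solutions converge pathwise, and the Gibbs measures converge in total variation.

Stationarity and (4) pass to limits in law, because they can be tested on bounded continuous functions of finitely many modes at finitely many times. We may therefore take $J$ finite and consider only the modes $|n|\le J$. The other modes are independent of these, linear and stationary.

The low modes form a Langevin system with invariant law proportional to $e^{-U(\mathsf q)-|\mathsf p|^2/2}$, where $U$ is smooth and $\nabla^2U\ge I$. Its generator is $\mathsf T+\nu\mathsf S$, with
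$$\mathsf T=\mathsf p\cdot\nabla_{\mathsf q}-\nabla U\cdot\nabla_{\mathsf p},\qquad \mathsf S=\Delta_{\mathsf p}-\mathsf p\cdot\nabla_{\mathsf p}.$$
Let $\nu=1$. By the Markov property, it suffices to prove $\|f_t\|\le2e^{-t/26}\|f_0\|$ for mean-zero solutions of $\partial_tf=(\mathsf T+\mathsf S)f$, in $L^2$ of the invariant law. We use the method of Dolbeault, Mouhot and Schmeiser [DMS]. That convexity gives dimension-free rates is known from [CLW]. The computation below is justified because $C_c^\infty$ is a core for the generator [HN, §5.2].

Let $\Pi$ be the average in $\mathsf p$, and put $X=\|\Pi f\|$ and $Y=\|f-\Pi f\|$. Let $H=-\Delta_{\mathsf q}+\nabla U\cdot\nabla_{\mathsf q}$ and $h=(1+H)^{-1}\Pi f$. Convexity gives $H\ge1$ on mean-zero functions, and Bochner's formula gives $\|\nabla^2h\|\le\|Hh\|\le X$. We also have $\Pi\mathsf T\Pi=0$, $(\mathsf T\Pi)^*\mathsf T\Pi=H\Pi$, and
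$$\|\mathsf Th\|\le X/2,\qquad \mathsf S\mathsf Th=-\mathsf Th,\qquad \mathsf T^2h=-Hh+(\mathsf p\otimes\mathsf p-I):\nabla^2h .$$
Therefore
$$\begin{aligned}\frac d{dt}\langle\mathsf Th,f\rangle&=-\|(1+H)^{-1/2}\Pi\mathsf Tf\|^2-\langle\mathsf T^2h,f\rangle-\langle\mathsf Th,f\rangle\\&\ge-Y^2+\tfrac12X^2-(\sqrt2+\tfrac12)XY\ \ge\ \tfrac14X^2-5Y^2 .\end{aligned}$$
Also $\frac d{dt}\|f\|^2\le-2Y^2$. The quantity $\mathcal E=\|f\|^2-\frac13\langle\mathsf Th,f\rangle$ lies between $\frac{11}{12}\|f\|^2$ and $\frac{13}{12}\|f\|^2$. It satisfies $\mathcal E'\le-\frac1{12}\|f\|^2\le-\mathcal E/13$, which proves the claim. ∎

## 3. The main estimate

In this section $\Theta_N=\Theta_N^+$. By symmetry, the results also hold for $\Theta_N^-$. Fix $a>0$ satisfying (5), and fix $\sigma\in(1,2)$ with $\sigma\ge a\gamma-\gamma^2/2$. For dyadic $L\ge1$ let
$$G_L=\{z:\ \phi_M(z)\le a\log M\text{ for all dyadic }M\ge L\}.$$

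**Lemma 5.** *For every integer $p\ge2$, every $N\ge L$ and all $z_1,\dots,z_p\in\Lambda_T$,*
$$\mathbb E\Big[\Theta_N(z_1)\prod_{i=2}^p\Theta_N(z_i)\mathbf 1_{G_L}(z_i)\Big]\le C_p\prod_{i=2}^p\Big(L^\sigma+\sum_{j<i}|z_i-z_j|^{-\sigma}\Big),$$
*where $C_p$ does not depend on $L$ or $N$.*

*Proof.* For $i\ge2$ let $d_i=\min_{j<i}|z_i-z_j|$. Let $M_i\ge L$ be the largest dyadic number not exceeding $\min(N,\max(L,1/d_i))$. Put
$$Y_1=\phi_N(z_1),\qquad Y_i=(\phi_N-\phi_{M_i})(z_i)\quad(i\ge2).$$
If $z_i\in G_L$, then $e^{\gamma\phi_N(z_i)}\le M_i^{a\gamma}e^{\gamma Y_i}$. So the left side is at most
$$C_pN^{-p\gamma^2/2}\Big(\prod_{i\ge2}M_i^{a\gamma}\Big)\,\mathbb E\,e^{\gamma\sum_iY_i}.$$

By (7), $\operatorname{Var}Y_1=\log N+O(1)$ and $\operatorname{Var}Y_i=\log(N/M_i)+O(1)$. Let $j<i$ and $d=|z_i-z_j|$. Then $\frac12\min(N,1/d)\le M_i\le N$, so for every $M\ge1$,
$$\operatorname{Cov}(Y_i,\phi_M(z_j))=\log\frac{\min(N,M,1/d)}{\min(M_i,M,1/d)}+O(1)=O(1).$$
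Thus $\operatorname{Cov}(Y_i,Y_j)=O(1)$ for $i\neq j$. Evaluating the Gaussian expectation gives the bound $C_p\prod_{i\ge2}M_i^{a\gamma-\gamma^2/2}$. Each factor is at most $\max(L,1/d_i)^\sigma$. ∎

Let $\kappa=(2-\sigma)/4$, $1/q=1/2+\kappa$ and $\|w\|_*=\|w\|_{L^\infty_tL^q_x(\Lambda_T)}$. The spatial $L^{q'}$ norm of $|(t,\cdot)|^{-\sigma}$ is $O(|t|^{1-2\kappa-\sigma})$, which is integrable in $t$. So for $w\ge0$,
$$\sup_z\int_{\Lambda_T}w(z')|z-z'|^{-\sigma}dz'\lesssim\|w\|_*. \tag{9}$$
Integrate Lemma 5 against $\prod_i w(z_i)$, in the order $z_p,z_{p-1},\dots,z_1$. This gives
$$\Big\|\int_{\Lambda_T} w\,\Theta_N\mathbf 1_{G_L}\Big\|_{L^p(\mathbb P)}\lesssim_pL^\sigma\|w\|_*. \tag{10}$$
If the support of $w$ has diameter $O(1/L)$, then $L^\sigma\|w\|_{L^1}\lesssim\|w\|_*$ by (9). In that case (10) holds without the factor $L^\sigma$.

**Proposition 6 (all points).** *Let $\beta<\beta_*$.*

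*(a) Almost surely, $K*\Theta$ is continuous and $\sup_{\Lambda_T}K_\delta*\Theta\to0$ as $\delta\to0$. Moreover $K*\Theta_N\to K*\Theta$ uniformly on $\Lambda_T$, in probability.*

*(b) For each $\varepsilon>0$, $\ \limsup_N\mathbb P(\sup_{\Lambda_\delta}K*\Theta_N>\varepsilon)=o(\delta)$ as $\delta\to0$.*

*Proof.* Since $\gamma<\sqrt6-\sqrt2$, we can choose $a>\sqrt6$ in (5). By (8) and a union bound, for $1/L\le t\le T$,
$$\mathbb P(\Lambda_t\not\subset G_L)\lesssim t\,L^{3-a^2/2}. \tag{11}$$

Let $k_\delta=K\mathbf 1\{\delta\le t-|x|\le2\delta\}$, so that $K_\delta\le\sum_{i\ge0}k_{2^{-i}\delta}$. For $|h|\le\delta/4$ we have $k_\delta\le2K_{3\delta}(\cdot+h)$. Hence, for any positive measure $\mu$, $\sup_{\Lambda_T}k_\delta*\mu$ is at most twice the maximum of $K_{3\delta}*\mu$ over a fixed net of $O(\delta^{-3})$ points. Take an integer $p\ge6/\kappa$. By (6) and (10), for $N\ge L$,
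$$\Big\|\sup_{\Lambda_T}K_\delta*(\Theta_N\mathbf 1_{G_L})\Big\|_{L^p}\lesssim L^\sigma\sum_{i\ge0}(2^{-i}\delta)^{\kappa-3/p}\lesssim L^\sigma\delta^{\kappa/2}. \tag{12}$$

Choosing first $L$ large and then $\delta$ small in (11) and (12), we get
$$\lim_{\delta\to0}\limsup_{N}\mathbb P\Big(\sup_{\Lambda_T}K_\delta*\Theta_N>\varepsilon\Big)=0.$$
By lower semicontinuity and Fatou's lemma, $\sup_{\Lambda_T}K_\delta*\Theta\to0$ in probability. By monotonicity, this also holds almost surely. Since $K-K_\delta$ is continuous, (G1) shows that $(K-K_\delta)*\Theta_N$ converges uniformly, in probability, to the continuous function $(K-K_\delta)*\Theta$. This proves (a).

For (b), take $L\in[1/\delta,2/\delta)$. On $\Lambda_\delta$ we have $K*\Theta_N=K_\delta*\Theta_N$, and every weight used in (12) has support of diameter $O(\delta)$. So (12) holds on $\Lambda_\delta$ without the factor $L^\sigma$. The probability in (b) is therefore $O(\delta^{a^2/2-2}+\varepsilon^{-p}\delta^3)=o(\delta)$. ∎

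**Proposition 7 (typical points).** *Let $\beta^2<8\pi$. For a positive scheme, put*
$$I_N(\delta)=\int_{\Lambda_T}\min\big(1,S_N^2K_\delta*\Theta_N\big)\,d\Theta_N .$$
*Then $\lim_{\delta\to0}\limsup_N\mathbb EI_N(\delta)=0$. Moreover, almost surely, $K*\Theta<\infty$ at $\Theta$-almost every point.*

*Proof.* Since $\gamma<2$, we can choose $a>\gamma$ in (5). By (7), weighting $\mathbb P$ by $\Theta_N(z)$ shifts $\phi_M(z)$ by at most $\gamma\log M+O(1)$. Summing Gaussian tails over dyadic $M\ge L$ gives
$$\mathbb E\,\Theta_N(\Lambda_T\setminus G_L)\lesssim L^{-(a-\gamma)^2/2}.$$
On $G_L$, we bound the minimum by its second argument and use Lemma 5 with $p=2$, then (9) and (6). For $N\ge L$ this gives
$$\mathbb EI_N(\delta)\lesssim L^{-(a-\gamma)^2/2}+L^\sigma\delta^\kappa,$$
which proves the first claim.

For the second claim, take $S_N=\mathrm{Id}$ and replace $K_\delta$ by the smaller continuous kernel $K_\delta-K_{\delta'}$. Let $N\to\infty$ and then $\delta'\to0$. We obtain that $\mathbb E\int_{\Lambda_T}\min(1,K_\delta*\Theta)\,d\Theta\to0$ as $\delta\to0$. The integrand equals $1$ wherever $K*\Theta=\infty$. ∎

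## 4. Proof of Theorem 1

Write $\bar\Theta=\Theta^++\Theta^-$, and likewise $\bar\Theta_N$. Every subsequence has a further subsequence along which the convergences in (G1) and Proposition 6(a) hold almost surely, for both signs and all $T$. It suffices to argue along such a subsequence. Along it, $K_\delta*\bar\Theta_N\to K_\delta*\bar\Theta$ uniformly for each $\delta$.

If $|\mu|\le R\bar\Theta$, then $D*\mu$ differs from the continuous function $(D-D_\delta)*\mu$ by at most $R\sup K_\delta*\bar\Theta$. So $D*\mu$ is continuous. The same splitting shows:

**(D)** *If $|\mu_N|\le R\bar\Theta_N$ and $\mu_N\to\mu$ weakly on $\Lambda_T$, then $D*\mu_N\to D*\mu$ uniformly.*

**Existence and uniqueness.** Suppose a solution bounded by $R$ is known up to time $t_0<T$. The sources before $t_0$ contribute to (3) a continuous function $g$ with $\|g\|_{C(\Lambda_T)}\le C(R)$. On $[t_0,t_0+\delta]$, the remaining term has size and Lipschitz constant at most $C'(R)\sup_{\Lambda_T}K_\delta*\bar\Theta$ on the unit ball around $g$. So (3) is a contraction for a $\delta>0$ that depends on $R$ but not on $t_0$.

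This gives a maximal continuous solution, and its uniqueness among continuous solutions. By the previous paragraph, every bounded solution has a continuous version.

**Convergence.** Let $T<T_*$ and $R=\|v\|_{C(\Lambda_T)}+1$. In (2) and (3), replace $e^{\pm\beta y}$ by bounded Lipschitz functions that agree with them for $|y|\le R$. The modified equation (2) has a global solution $\tilde v_N$.

The operators $S_N$ are uniformly bounded on $C(\Lambda_T)$ and converge strongly to the identity. By weak compactness of the sources and (D), every subsequence of $\tilde v_N$ has a uniformly convergent subsequence, along which $S_N\tilde v_N$ has the same limit. That limit solves the modified equation (3), whose only solution is $v$ by the contraction argument.

Hence $\tilde v_N\to v$ and $S_N\tilde v_N\to v$. For large $N$ the modification is inactive, so $\tilde v_N=v_N$. Convergence in $C([0,T];\mathcal H)$ in probability follows from (C) and (G3). This proves (a).

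The same compactness argument shows that (3) has a continuous solution on $\Lambda_T$ whenever $\liminf_N\|v_N\|_{C(\Lambda_T)}<\infty$.

**Global existence.** We use Bourgain's invariant measure argument [Bo], with scheme (B). Let $\delta=T/J$ and $\bar\mu_N=2C_N\cosh(\beta Q_Nu_N)$. For $0\le j<J$ put
$$Z_j=\sup_{[j\delta,\,j\delta+T]\times\mathbb T^2}K*\big(\mathbf 1_{[j\delta,(j+1)\delta]}\,\bar\mu_N\big).$$
By (2), $\|v_N\|_{C(\Lambda_T)}\lesssim\sum_jZ_j$. By Lemma 4, the $Z_j$ all have the same law under $\mathbb P_N$.

A continuity argument in (2) gives an $\varepsilon_0>0$, independent of $N$ and $\delta$, with the following property. If $\sup_{\Lambda_\delta}K*\bar\Theta_N\le\varepsilon_0$, then $|S_Nv_N|\le1$ on $\Lambda_\delta$. In that case $Z_0\le e^\beta\sup_{\Lambda_T}K*\bar\Theta_N$, and the right side is tight by Proposition 6(a). Since $\mathbb P_N\le C\mathbb P$, Proposition 6(b) gives
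$$\lim_{R\to\infty}\limsup_N\mathbb P_N\big(\|v_N\|_{C(\Lambda_T)}>R\big)\le J\cdot o(T/J).$$
Letting $J\to\infty$ shows that the left side is zero.

The same then holds under $\mathbb P_\rho$, by convergence in total variation, and under $\mathbb P$, by equivalence. By Fatou's lemma, $\liminf_N\|v_N\|_{C(\Lambda_T)}<\infty$ almost surely. Hence $T_*=\infty$. Stationarity passes to the limit from Lemma 4.

Finally, suppose $\lambda_+>0=\lambda_-$. Every solution is bounded above, because $D\ge-C_T$ and the source is a finite positive measure. The source is therefore at most a multiple of $\Theta^+$, so the solution has a continuous version and equals $v$. ∎

## 5. Proof of Theorem 2

Since $\sqrt6-\sqrt2<\gamma<2$, we can fix $a'<a<\sqrt6$ with $\alpha:=a'\gamma-\gamma^2/2-2>0$.

Let $r_j=2^{-j}$. Given $z$, let $B_j$ be the open ball with centre $z-(r_j,0)$ and radius $r_j/10$. Let $B_j'$ be the concentric closed ball of half that radius. A point of $B_{j+1}$ and a point of $B_j$ differ by a time in $[0.35r_j,r_j]$ and by a distance of at most $0.15r_j$ in space. Therefore
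$$D(y-y')\gtrsim1/r_j\qquad(y\in B_{j+1},\ y'\in B_j). \tag{13}$$

**Lemma 8.** *Almost surely, there is a dense set of points $z$ at which*
$$r_j^{-1}\Theta^+(B_j')\to\infty\qquad\text{and}\qquad r_j^{-1}\Theta^-(B_j)\to0 .$$

*Proof.* Let $z$ range over $O=(t_1,t_2)\times\mathbb T^2$ with $t_1>0$. Let $j$ be large and $M\ge1/r_j$. By the Cameron–Martin formula and (7), weighting $\mathbb P$ by $\Theta_M^{[a]}(z)$ multiplies $\Theta^\pm$ on $B_j$ by a function comparable to $r_j^{\mp a\gamma}$. Using (G2) and the first moment, we get
$$\mathbb E\int_O\Big[\big(r_j^{-1}\Theta^+(B_j')\big)^{-s}+r_j^{-1}\Theta^-(B_j)\Big]\Theta_M^{[a]}(dz)\lesssim r_j^{\,s(\alpha-\gamma^2s/2)}+r_j^{2}.$$
The bracket is lower semicontinuous in $z$. By Fatou's lemma, the same bound holds with $\Theta^{[a]}$ in place of $\Theta^{[a]}_M$. For small $s>0$ the bound is summable in $j$. So both limits hold at $\Theta^{[a]}$-almost every point, and $\Theta^{[a]}$ charges every open set. ∎

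**Part (a).** Suppose a solution satisfies $|v|\le R$ on an open set, and choose $z$ in that set as in Lemma 8. Let $0\le\psi_j\le1$ be a bump function supported in $B_j$, equal to $1$ on $B_j'$, with $\|\mathcal L^*\psi_j\|_{L^1}\lesssim r_j$. Apply $\mathcal L$ to (3) and test against $\psi_j$. This gives
$$|\lambda_+|e^{-\beta R}\Theta^+(B_j')\lesssim Rr_j+|\lambda_-|e^{\beta R}\Theta^-(B_j),$$
which contradicts Lemma 8 as $j\to\infty$.

**Part (b): non-existence.** We may assume $T\le1$, so that $D\ge0$. Let $v$ be a solution and $\mu=e^{\beta v}\Theta^+$. Then $\beta v=|\lambda_+|\beta^2D*\mu\ge0$.

Choose $z$ as in Lemma 8, with time coordinate in $(0,T/2)$. Put $y_j=\mu(B_j)/r_j$ and $\theta_j=\Theta^+(B_j)/r_j$. By (13), there is $c_1>0$ such that
$$y_j\ge\theta_j,\qquad y_{j+1}\ge\theta_{j+1}e^{c_1y_j}. \tag{14}$$
Since $\theta_j\to\infty$, we have $y_{j+1}\ge4y_j>0$ for all $j\ge j_0$. That is, $\mu(B_{j+1})\ge2\mu(B_j)$. So $\mu$ is infinite, a contradiction.

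**Part (b): divergence.** For a positive scheme, let $\mu_N=e^{\beta S_Nv_N}\Theta_N^+$, and suppose that $v_N$ exists up to time $T$. For fixed $j$ and large $N$, (13) holds for $S_N^2D$, so (14) holds for $\mu_N$ and $\Theta^+_N$.

Along any subsequence on which $\Theta_N^+\to\Theta^+$ almost surely, the doubling therefore holds for any fixed number of steps once $N$ is large. Thus $\mu_N(\Lambda_{T/2})\to\infty$. Since $\int D(t,x)\,dx=e^{-\nu t/2}\sin(mt)/m$, we have $\int v_N(T,x)\,dx\ge c_T\,\mu_N(\Lambda_{T/2})$ with $c_T>0$.

**Part (b): lifespan in scheme (A).** Let $O=(T/2,T)\times\mathbb T^2$. Let $E_N$ be the open set of $z\in O$ such that $\inf_{B(z,1/N)}\phi_N<a'\log N$. For $M\ge N$, weighting by $\Theta_M^{[a]}(z)$ shifts $\phi_N$ on this ball by $a\log N+O(1)$. By (8) and Fatou's lemma, $\mathbb E\,\Theta^{[a]}(E_N)\to0$.

Since $\Theta^{[a]}(O)>0$ almost surely, with probability tending to one there is a point $z\in O\setminus E_N$. On $B(z,1/N)$ we then have $\Theta_N^+\gtrsim N^{2+\alpha}$.

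Suppose $v_N$ exists up to time $T$. Then (14) holds for $\mu_N$ and $\Theta_N^+$ at this point $z$. Let $j_0$ be the least integer with $r_{j_0}\le1/(2N)$. Then $\theta_{j_0+i}\gtrsim N^\alpha4^{-i}$, and so
$$y_{j_0}\gtrsim N^\alpha,\qquad y_{j_0+i+1}\gtrsim N^\alpha4^{-i}y_{j_0+i}^2 .$$
For large $N$, induction gives $y_{j_0+i}\ge4^i$ for all $i$. Then $\mu_N(B_j)\to\infty$, which is impossible. So with probability tending to one, the lifespan is at most $T$. ∎

## 6. Proof of Theorem 3

### Part (a)

Put $c=\lambda_+\beta^2$, $\Theta_N=\Theta_N^+$ and $\mu_N=e^{\beta S_Nv_N}\Theta_N$. Equation (2) becomes
$$\mu_N=\exp(-cS_N^2D*\mu_N)\,\Theta_N .$$
Recall that $D\ge0$ for $t\le1$ and $D\ge-C_T$ for $t\le T$. Hence $\mu_N\le e^{cC_T\mu_N(\Lambda_k)}\Theta_N$ on $\Lambda_{k+1}\cap\Lambda_T$. By induction on $k$, $\mu_N(\Lambda_T)$ is bounded by a fixed increasing function of $\Theta_N(\Lambda_T)$.

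Thus $v_N$ is global, the variables $R_N=e^{cC_T\mu_N(\Lambda_T)}$ are tight, and $\mu_N\le R_N\Theta_N$ on $\Lambda_T$. Tightness of $\vec u_N$ follows from (C) and (G3).

Now remove the singular part of the kernel. Both $\exp(-cS_N^2D*\mu_N)$ and $\exp(-cS_N^2(D-D_\delta)*\mu_N)$ are at most $R_N$. Their exponents differ by at most $cR_NS_N^2K_\delta*\Theta_N$. So, in total variation on $[0,T)\times\mathbb T^2$,
$$\big\|\mu_N-e^{-cS_N^2(D-D_\delta)*\mu_N}\Theta_N\big\|\le R_N(1+cR_N)\,I_N(\delta). \tag{15}$$

Take a subsequential limit in law $(\vec\Psi,\vec u,\Theta,\mu)$ of $(\vec\Psi,\vec u_N,\Theta_N,\mu_N)$, with the vague topology on measures. By (G1), $\Theta$ is the chaos of $\Psi$. By Skorokhod's theorem, we may assume the convergence is almost sure.

Since $D-D_\delta$ is continuous, the exponent in (15) converges uniformly. Total variation is lower semicontinuous. So (15), Proposition 7 and Fatou's lemma give
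$$\big\|\mu-e^{-c(D-D_\delta)*\mu}\Theta\big\|\longrightarrow0\quad\text{in probability as }\delta\to0 .$$
This also holds under $\mathbb P_\rho$, because $\mathbb P_\rho\le C\mathbb P$.

For small $\delta$, the kernels $D-D_\delta$ are bounded below and increase to $D$ as $\delta\downarrow0$. Hence $(D-D_\delta)*\mu\uparrow D*\mu$ everywhere, and
$$\mu=e^{-cD*\mu}\,\Theta.$$
In particular, $\mu$ is at most a multiple of $\Theta$ on $\Lambda_T$. So $D*\mu$ converges absolutely $\Theta$-almost everywhere, by Proposition 7. It also does so Lebesgue-almost everywhere, because $K$ is locally integrable.

Therefore $v=-\beta\lambda_+D*\mu$ solves (3) on every $\Lambda_T$. Passing to the limit in (2) in distributions gives $u=\Psi+v$. Under $\mathbb P$, the first marginal of the limit is the original law of $\vec\Psi$. So (3) has a global solution for almost every realization of the data and noise.

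### Part (b)

We use the compactness method of Albeverio and Cruzeiro [AC]. Since $\mathbb P_N\to\mathbb P_\rho$ in total variation, we may work under $\mathbb P_N$.

Let $F_N(u)=Q_NV_N'(Q_Nu)$. By (G3) it converges, in $\rho_0$-probability, to the nonlinearity $F(u)$ in (1). Since $|V_N'|\le\beta V_N$,
$$\|F_N(u)\|_{L^1}^2\,\frac{d\rho_N}{d\rho_0}\lesssim\sup_{y\ge0}y^2e^{-y}<\infty. \tag{16}$$
By stationarity, $F_N(u_N)$ is bounded in $L^2(\mathbb P_N;L^2_tL^1_x)$. Tightness follows from (C).

Every limit $\vec u$ is stationary with marginal $\rho$. For $\nu=1$, the noise is a continuous linear function of $\vec\Psi$. The independence of its increments after time $t$ from $(\vec\Psi,\vec u)|_{[0,t]}$ therefore passes to the limit.

Take test functions $\theta(t)$ and $\varphi(x)$, and a bounded continuous function $\Phi$ on $H^{-\epsilon}$. Equation (B) and stationarity give
$$\mathbb E_N\min\Big(1,\Big|\langle\mathcal L(u_N-\Psi),\theta\varphi\rangle+\int\theta(t)\Phi(u_N(t))\,dt\Big|\Big)\le\|\theta\|_{L^1}\int|\langle F_N,\varphi\rangle-\Phi|\,d\rho_N .$$
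The left side is the expectation of a bounded continuous functional, so it passes to the limit. By (16) and bounded convergence, the right side tends to $\|\theta\|_{L^1}\int|\langle F,\varphi\rangle-\Phi|\,d\rho$.

Now let $\Phi\to\langle F,\varphi\rangle$ in $L^1(\rho)$, and use that $\vec u(t)$ has law $\rho$. We obtain $\mathcal L(u-\Psi)+F(u)=0$, which is (1).

### Part (c)

By Lemma 4, the bound (4) holds for every $N$. As noted in that proof, it passes to limits in law. For a probability density $f\in L^2(\rho)$ and bounded $G$, it gives
$$\Big|\mathbb E\big[f(\vec u(0))G(\vec u(t))\big]-\int G\,d\rho\Big|\le2e^{-t/26}\|f\|_{L^2(\rho)}\|G\|_\infty .$$
This is convergence in total variation. The case of a general density follows by approximation in $L^1(\rho)$. ∎

## References

[AC] S. Albeverio, A. B. Cruzeiro, *Global flows with invariant (Gibbs) measures for Euler and Navier–Stokes two dimensional fluids*, Comm. Math. Phys. 129 (1990).

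[Be] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. 22 (2017).

[Bo] J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. 166 (1994).

[CH] I. Chevyrev, M. Hofstetter, *Langevin dynamics for weighted exponential models in the $L^1$ regime*, arXiv:2612.07704.

[CLW] Y. Cao, J. Lu, L. Wang, *On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics*, Arch. Ration. Mech. Anal. 247 (2023).

[DMS] J. Dolbeault, C. Mouhot, C. Schmeiser, *Hypocoercivity for linear kinetic equations conserving mass*, Trans. Amer. Math. Soc. 367 (2015).

[FZ] J. Forlano, Y. Zine, *Invariant Gibbs dynamics for the hyperbolic sinh-Gordon model*, arXiv:2602.14996.

[G] C. Garban, *Dynamical Liouville*, J. Funct. Anal. 278 (2020); arXiv:1805.04507.

[HKK] M. Hoshino, H. Kawabi, S. Kusuoka, *Stochastic quantization associated with the $\exp(\Phi)_2$-quantum field model driven by space-time white noise on the torus in the full $L^1$-regime*, arXiv:2007.08171.

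[HN] B. Helffer, F. Nier, *Hypoelliptic Estimates and Spectral Theory for Fokker–Planck Operators and Witten Laplacians*, Lecture Notes in Math. 1862 (2005).

[K] J.-P. Kahane, *Sur le chaos multiplicatif*, Ann. Sci. Math. Québec 9 (1985).

[ORW] T. Oh, T. Robert, Y. Wang, *On the parabolic and hyperbolic Liouville equations*, Comm. Math. Phys. 387 (2021); arXiv:1908.03944.

[RV] R. Robert, V. Vargas, *Gaussian multiplicative chaos revisited*, Ann. Probab. 38 (2010).

[S] A. Shamov, *On Gaussian multiplicative chaos*, J. Funct. Anal. 270 (2016).

[ST] C. Sun, N. Tzvetkov, *New examples of probabilistic well-posedness for nonlinear wave equations*, J. Funct. Anal. 278 (2020).
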